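\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{mdframed}
\usepackage[colorlinks,linkcolor=red!60!black,citecolor=green!45!black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Otil}{\tilde{O}}
\newenvironment{wrapper}{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20]}{\end{mdframed}}

\title{Explicit Dynamic Matching with $(2-1/\log n)$-Approximation\\ in Polylogarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
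\maketitle

\begin{abstract}
We give a deterministic algorithm with \emph{polylogarithmic} worst-case update time that maintains an \emph{explicit} matching with approximation ratio \emph{strictly below $2$}, in general graphs undergoing edge insertions and deletions. The ratio is $2-\frac{\log\log n}{\log n}$. In this time regime, a ratio below $2$ was known only for estimating the size of the maximum matching.

More generally, for every $k\ge 2$ we obtain ratio $2-\frac{2}{k+O(\log k)}$ in update time $n^{1/k}\cdot\poly(k,\log n)$. Earlier explicit algorithms with this update time improved on $2$ by an amount at best exponentially small in $k$. Equivalently, we lower the update time for explicit $(2-\eps)$-approximation from $\Otil(n^{O(1/\log(1/\eps))})$ to $\Otil(n^{O(\eps)})$.

Our algorithm simulates an online algorithm whose edges arrive in $k$ batches. It imposes edge-degree constraints on warped degrees, where the warping follows a Gaussian curve that changes from batch to batch. Whether a \emph{constant} ratio below $2$ can be maintained explicitly in polylogarithmic time remains open.
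\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

Few problems have shaped the design of algorithms as much as maximum matching. Its study gave rise to early primal-dual algorithms \cite{Kuh55} and to the description of combinatorial objects by polytopes \cite{Edm65}. Both ideas are used in this paper.

In the \emph{dynamic} version of the problem, edges of an $n$-node graph $G$ are inserted and deleted one at a time. After each such update we must hold a matching that is \emph{$\alpha$-approximate}, meaning that its size is at least $\mu(G)/\alpha$, where $\mu(G)$ is the maximum matching size. The time spent per update is the \emph{update time}. Under standard conjectures, exact solutions require polynomial update time \cite{AV14,HKNS15}, so the main issue is how the update time depends on $\alpha$.

At $\alpha=2$ the problem is well understood. Onak and Rubinfeld \cite{OR10} obtained a constant approximation in polylogarithmic time. Baswana, Gupta and Sen \cite{BGS15} and Solomon \cite{Sol16} then maintained maximal matchings, which are $2$-approximate, in logarithmic and constant amortized time, respectively. A ratio of $2+\eps$ is achievable deterministically in polylogarithmic time, even in the worst case \cite{BHN16,BK21,Kis22}.

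Below $2$, all known algorithms that maintain a matching take polynomial time. The classical bounds are $O_\eps(\sqrt m)$ for ratio $1+\eps$ \cite{GP13} and $O_\eps(m^{1/4})$ for ratio $3/2+\eps$ \cite{BS15,BS16}, where $m$ is the number of edges.\footnote{The notation $O_\eps(\cdot)$ hides factors that depend only on $\eps$, and $\Otil(\cdot)$ hides polylogarithmic factors as well.} For every constant $k$, some ratio below $2$ is achievable in time $\Otil(n^{1/k})$ \cite{BLM20,Waj20,BK21,BK22}. However, the gain over $2$ that these works prove decays at least exponentially in $k$. It is $2^{-O(k)}$ in \cite{BLM20}, and $2^{-2^{O(k)}}$ for the hierarchical sparsifiers of Behnezhad and Khanna \cite{BK22}. Such a gain is smaller than the $1/\poly(\log n)$ error that these methods incur when run in polylogarithmic time.

Bhattacharya, Kiss, Saranurak and Wajc \cite{BKSW23}, and independently Behnezhad \cite{Beh23}, went below $2$ in polylogarithmic time for the \emph{value} version of the problem. Their randomized algorithms estimate $\mu(G)$ by sampling, and do not produce a matching of the estimated size. This left open the following question, which goes back to \cite{OR10} and heads the list of open problems in \cite{BKSW23}.
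\begin{quote}
\emph{Can a matching itself, and not just its size, be maintained with approximation ratio below $2$ in polylogarithmic update time?}
\end{quote}

\subsection{Our Results}\label{sec:results}

We show that it can, with an inverse-logarithmic margin. We call a maintained matching \emph{explicit} if its edges are stored in a dictionary, so that they can be listed and the mate of any node can be looked up.

\begin{wrapper}
\begin{thm}\label{thm:main}
For all sufficiently large $n$, there is a deterministic algorithm that maintains an explicit $\big(2-\frac{\log\log n}{\log n}\big)$-approximate matching in a fully dynamic $n$-node general graph, with $\poly(\log n)$ worst-case update time.
\end{thm}
\end{wrapper}

Theorem~\ref{thm:main} is one point of the following tradeoff, which improves the dependence on $k$ in \cite{BLM20,BK22} at least exponentially. Here $\Delta\le n$ is a given upper bound on the maximum degree.

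\begin{thm}\label{thm:tradeoff}
For every integer $k\ge2$, there is a deterministic algorithm that maintains an explicit $\big(2-\frac{2}{k+O(\log k)}\big)$-approximate matching in a fully dynamic general graph, with worst-case update time $\Delta^{1/k}\cdot\poly(k,\log n)$.
\end{thm}

Thus a $(2-\eps)$-approximate matching can be maintained in time $n^{(1/2+o(1))\eps}\cdot\poly(1/\eps,\log n)$, where the $o(1)$ term vanishes as $\eps\to0$. The previous exponent was $O(1/\log(1/\eps))$.

The margin in Theorem~\ref{thm:main} tends to zero as $n$ grows. We therefore do not settle the strongest form of the question, which asks for a constant below $2$. Our bounds are also aimed at large $k$, and do not improve the ratios of \cite{BS16,BK22} at update times $n^{1/2}$, $n^{1/3}$ and $n^{1/4}$.

\paragraph{Secondary results.}
Our analysis is primal-dual, and the dual solution can be maintained too. This yields the same tradeoff for minimum vertex cover in bipartite graphs (Theorem~\ref{thm:cover}). We also show that the coefficient $2$ in the term $2/k$ is the best that our method can give (Remark~\ref{rem:tight}).

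\subsection{Our Techniques}\label{sec:techniques}

We organize the edges in $k$ levels, which are rebuilt at geometrically increasing frequencies. Each level selects some of its edges and gives them a common weight. The remaining edges are discarded until that level is next rebuilt. A rarely rebuilt level uses a tiny weight, so deletions harm it slowly. The next level sees only the selected edges and the recently inserted ones, so it is cheaper to rebuild. Since a level commits to its weights before the later levels' edges are known, the levels face an online problem with $k$ batches of edges. Polylogarithmic time calls for $k\approx\log n/\log\log n$. We therefore need an online rule whose gain over $2$ is inverse polynomial in $k$, and which tolerates approximate computation.

Our rule is a variant of the edge-degree constrained subgraph (EDCS) of Bernstein and Stein \cite{BS15}. In fractional terms, an EDCS uses an edge $uv$ only if the loads of its endpoints satisfy $X_u+X_v\le1$, and discards it only if $X_u+X_v\ge1$. In batch $i$ we apply the same test to the \emph{scores} $f_i(X_u)$ and $f_i(X_v)$, where $f_i$ is a slightly convex function. The largest scores that the nodes ever reach form a fractional vertex cover. We must show that scores rise slowly compared with loads.

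Convexity alone does not achieve this. It helps when a node's load makes a large jump within one batch, but it is harmful when the load grows in small steps. So we also lower $f_i$ a little in every batch, which helps most when the steps are small. The two effects together give a gain for every step size. Gaussian curves balance them asymptotically optimally.

The dynamic implementation needs two more ingredients. First, we compute each level by a few scans of its edges, and stop as soon as the constraints hold in aggregate. This takes near-linear time however the insertions are distributed over the nodes. Second, we keep all weights small and add large weights only in the analysis, along a single matching. Odd cycles then cause almost no loss.

\subsection{Further Related Work}\label{sec:related}

\paragraph{Dynamic matching.}
For size estimation, the ratio $1.707+\eps$ obtained in \cite{BKSW23} for bipartite graphs was extended to general graphs in \cite{ABR24}, and ratio $1+\eps$ is achievable in time $m^{1/2-\Omega_\eps(1)}$ \cite{BKS23}. For explicit $(1+\eps)$-approximation, Liu \cite{Liu24} obtained update time $n/2^{\Omega(\sqrt{\log n})}$. The algorithms of \cite{BG24,AKK25} have update times governed by the density of ordered Ruzsa--Szemer\'edi graphs, for which no truly sublinear bound is known.

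\paragraph{Online and streaming matching.}
Lee and Singla \cite{LS20} introduced edge arrivals in $k$ batches, and obtained competitive ratio $\frac12+2^{-O(k)}$. Gamlath et al.~\cite{GKM19} proved an upper bound of $\frac12+\frac1{2k+2}$. Wajc \cite{Waj26} recently gave asymptotically tight bounds for fractional matching under edge arrivals, in terms of the number of nodes. For one-sided vertex arrivals in batches, Feng and Niazadeh \cite{FN21} solve a different convex program in each batch, as we do. Our way of charging a cover to a fractional matching is in the style of Wang and Wong \cite{WW15}. Finally, Assadi, Jiang and Xiang \cite{AJX26} showed that no single-pass semi-streaming algorithm has a constant approximation ratio below $2$.

\section{Preliminaries}\label{sec:prelims}

The graph has a fixed node set $V$ and starts with no edges. We write $G^t$ for the graph after $t$ updates, and identify graphs with their edge sets.

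\paragraph{Notation.}
For a nonnegative edge weighting $x$, let $\|x\|=\sum_e x_e$. The \emph{load} of a node $v$ is $\sum_{e\ni v}x_e$, and $x$ is a \emph{fractional matching} if all loads are at most $1$. The endpoints of a maximum matching touch every edge. Hence
\begin{equation}\label{eq:trivial}
\|x\|\le 2c\cdot\mu(G)\qquad\text{for every weighting $x$ of $G$ with all loads at most $c$.}
\end{equation}
For a multigraph $F$, both $|F|$ and $\deg_F$ count multiplicities, and $F\cap G$ retains all copies of those edges that belong to $G$.

\subsection{Previous building blocks}

We use the following static algorithms. The vertex cover is obtained in the standard way, by cutting the alternating search layers after $O(1/\eta)$ phases of the Hopcroft--Karp algorithm.

\begin{prop}[\cite{DP14,HK73}]\label{prop:static}
In a graph with $m$ edges, a matching of at least $(1-\eta)$ times the maximum size can be computed deterministically in time $m\cdot\poly(1/\eta)$. In a bipartite graph, so can a vertex cover of at most $(1+\eta)$ times the minimum size.
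\end{prop}

The next two facts are well known, and are proved in Appendix~\ref{app:blocks} for completeness. The first is degree splitting, as used for dynamic rounding in \cite{BHN16,BK21}. The second follows from Edmonds' description of the matching polytope.

\begin{prop}\label{prop:thin}
Given a multigraph $F$ and a power of two $r$, one can deterministically compute in near-linear time a sub-multigraph $F'=\textsc{Thin}_r(F)$ with $|F'|\ge|F|/r$ and $\deg_{F'}(v)\le\deg_F(v)/r+4$ for all $v$.
\end{prop}

\begin{prop}\label{prop:light}
Let $z$ be a fractional matching in a graph $H$, let $N$ be a matching, and let $\eta\in(0,1)$. If $z_e\le\eta^2$ for all $e\notin N$, then $\mu(H)\ge(1-\eta)\|z\|$.
\end{prop}

\subsection{New algorithmic primitive: Schedules}

Our algorithms depend on a sequence of curves, about which they need only the following property.

\begin{Def}\label{def:schedule}
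Let $\Gamma\in[\frac12,1)$ and $\rho=\frac{\Gamma}{1-\Gamma}$. A \emph{$(k,\Gamma)$-schedule} is a sequence $T_0\le T_1\le\dots\le T_k$ of increasing bijections of $[0,1]$ such that, for all $i\in[k]$ and all $0\le y'<y$ and $0\le z'<z$ with $y+z\le1$,
\begin{equation}\label{eq:schedule}
\frac{T_i(y)-T_{i-1}(y')}{y-y'}\cdot\frac{T_i(z)-T_{i-1}(z')}{z-z'}\ \ge\ \rho^2 .
\end{equation}
Its \emph{load functions} are $L_i(y)=\Gamma y+(1-\Gamma)T_i(y)$. Its \emph{score functions} are $f_i=L_i^{-1}$ on $[0,1]$, extended by $f_i(X)=X$ for $X>1$.
\end{Def}

Each $f_i$ is strictly increasing, with $f_i(0)=0$ and $f_i(1)=1$. It is $2$-Lipschitz because $\Gamma\ge\frac12$. We prove the following lemma in Section~\ref{sec:gaussian}.

\begin{lem}\label{lem:schedule}
For every $k\ge1$ there is a $(k,\Gamma)$-schedule with
\[
\frac1\Gamma=1+e^{-\lambda},\qquad\text{where}\quad\lambda=\frac{2}{k+40\ln k+1000}.
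\]
Its score functions can be evaluated to any additive error $\eta$ in time $\poly(k,1/\eta)$.
\end{lem}

\section{Algorithms for Batched Arrivals}\label{sec:batch}

This section develops the main idea in a setting without deletions or time limits. Edges arrive in $k$ batches. When batch $i$ arrives, we irrevocably choose a nonnegative weighting $x^i$ of its edges. The sum $x=x^1+\dots+x^k$ must be a fractional matching. We write $X^i_v$ for the load of $v$ under $x^1+\dots+x^i$, with $X_v^0=0$.

\subsection{From schedules to large fractional matchings}

Fix a $(k,\Gamma)$-schedule. We call $x^1,\dots,x^k$ \emph{balanced} if for every $i$ and every edge $uv$,
\begin{equation}\label{eq:balanced}
x^i_{uv}>0\quad\Longrightarrow\quad f_i(X^i_u)+f_i(X^i_v)\le1 .
\end{equation}
The next lemma shows that a balanced sequence pays for the highest score that each node attains.

\begin{lem}\label{lem:account}
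Let $x^1,\dots,x^k$ be balanced, and let $y_v=\max_{i\in[k]}f_i(X^i_v)$. Then $x$ is a fractional matching, and
\[
\text{(a)}\quad \|x\|\ge\Gamma\sum_v y_v,\qquad\qquad
\text{(b)}\quad 1-X^k_v\ge\Gamma(1-y_v)\ \text{ for all } v.
\]
\end{lem}
\begin{proof}
If the load of $v$ increases in batch $i$, then $f_i(X^i_v)\le1$ by \eqref{eq:balanced}, and so $X^i_v\le1$. Hence all loads and scores lie in $[0,1]$.

Let $y^i_v=\max_{0\le j\le i}f_j(X^j_v)$, so that $y^0_v=0$ and $y^k_v=y_v$. For all $i\ge 0$ we have
\begin{equation}\label{eq:loadbound}
X^i_v=L_i(f_i(X^i_v))\le L_i(y^i_v).
\end{equation}
Taking $i=k$ and using $T_k\le1$ gives (b).

For (a), fix a batch $i$ and let $d_v=X^i_v-X^{i-1}_v$. Say that $v$ \emph{rises} if $y^i_v>y^{i-1}_v$. For such a node \eqref{eq:loadbound} is an equality at index $i$. Using \eqref{eq:loadbound} also at index $i-1$, we get
\[
d_v\ge L_i(y^i_v)-L_{i-1}(y^{i-1}_v)=\Gamma(y^i_v-y^{i-1}_v)\Big(1+\frac{S_v}{\rho}\Big),
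\quad\text{where } S_v=\frac{T_i(y^i_v)-T_{i-1}(y^{i-1}_v)}{y^i_v-y^{i-1}_v}>0 .
\]
Set $p_v=\rho/(\rho+S_v)$ if $v$ rises, and $p_v=0$ otherwise. Then $\Gamma(y^i_v-y^{i-1}_v)\le p_vd_v$ for every $v$.

We claim that $p_u+p_v\le1$ whenever $x^i_{uv}>0$. This is clear if at most one endpoint rises. If both rise, then $y^i_u+y^i_v\le1$ by \eqref{eq:balanced}. So $S_uS_v\ge\rho^2$ by \eqref{eq:schedule}, which is equivalent to $p_u+p_v\le1$. It follows that
\[
\Gamma\sum_v(y^i_v-y^{i-1}_v)\le\sum_vp_vd_v=\sum_{uv}x^i_{uv}(p_u+p_v)\le\|x^i\| .
\]
Summing over $i$ proves (a).
\end{proof}

This immediately gives an online algorithm, which our dynamic algorithm will imitate.

\begin{prop}\label{prop:online}
Given a $(k,\Gamma)$-schedule, one can choose $x^1,\dots,x^k$ online so that $x$ is a fractional matching with $\|x\|\ge\Gamma\cdot\mu(G)$, where $G$ is the union of the batches.
\end{prop}
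\begin{proof}
In batch $i$, choose $x^i\ge0$ to maximize the concave function $\|x^i\|-\sum_v\int_0^{X^i_v}f_i$. A maximizer exists since the integrals grow quadratically. By first-order optimality, every edge $uv$ of the batch has $f_i(X^i_u)+f_i(X^i_v)\ge1$, with equality if $x^i_{uv}>0$. So the sequence is balanced, and $y_u+y_v\ge1$ on every edge of $G$. Hence $\sum_vy_v\ge\mu(G)$, and Lemma~\ref{lem:account} applies.
\end{proof}

\begin{remark}\label{rem:tight}
The hard instance of \cite[Section 2]{GKM19} arrives in at most $k$ batches. For even $k$, it shows that no fractional online algorithm guarantees more than $(\frac12+\frac1{2k+2})\mu(G)$. Lemma~\ref{lem:schedule} gives $\Gamma=\frac12+\frac1{2k}-O(\frac{\log k}{k^2})$, which is therefore optimal up to the last term.
\end{remark}

\subsection{The Gaussian schedule}\label{sec:gaussian}

Let $\Phi$ be the standard normal distribution function. We use the curves
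\[
T_i(y)=\Phi\big(\Phi^{-1}(y)+\sigma_i\big),\qquad 0<\sigma_0<\sigma_1<\dots<\sigma_k,
\]
with $T_i(0)=0$ and $T_i(1)=1$, and we aim for $\rho=e^{\lambda}$.

\medskip\noindent\textbf{Intuition:}
For a single curve $T$ with shift $\sigma$, we have $T'(y)T'(1-y)=e^{-\sigma^2}$ for every $y$. So infinitesimal steps along a fixed curve miss the target $\rho^2$ by a factor $e^{h}$, where $h=2\lambda+\sigma^2$. Now raise the shift by $\delta$, and consider a step of small length $\ell$ in the coordinate $\Phi^{-1}(y)$. Concavity increases the corresponding factor of \eqref{eq:schedule} by a fraction of about $\sigma\ell/2$. The new shift increases it by a fraction of about $\delta/\ell$. These add up to at least $\sqrt{2\sigma\delta}$ for every $\ell$, so $\delta\approx h^2/(8\sigma)$ should suffice. Then $h$ grows by about $h^2/4$ per batch, and starting from $h\approx2\lambda$ it stays small for about $2/\lambda$ batches.

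\medskip
The following lemma makes one step precise. Its proof is a calculation, given in Appendix~\ref{app:step}.

\begin{lem}\label{lem:step}
Let $\lambda,\sigma>0$ satisfy $h:=2\lambda+\sigma^2\le\min\{\sigma,\frac1{20}\}$, and let $\delta=\frac{(1+4h)h^2}{8\sigma}$. For all $-\infty\le a'<a<\infty$ and $-\infty\le b'<b<\infty$ with $a+b\le0$,
\[
\frac{\Phi(a+\sigma+\delta)-\Phi(a'+\sigma)}{\Phi(a)-\Phi(a')}\cdot
\frac{\Phi(b+\sigma+\delta)-\Phi(b'+\sigma)}{\Phi(b)-\Phi(b')}\ \ge\ e^{2\lambda}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
Define
\[
\sigma_0=4\lambda,\qquad h_i=2\lambda+\sigma_i^2,\qquad\delta_i=\frac{(1+4h_i)h_i^2}{8\sigma_i},\qquad\sigma_{i+1}=\sigma_i+\delta_i .
\]
Then $h_{i+1}-h_i=(1+4h_i)h_i^2/4+\delta_i^2\ge h_i^2/4$. So there is a first index $J$ with $h_J>\frac1{20}$.

For $i<J$ we have $4\lambda\le\sigma_i\le\frac14$, and hence $h_i\le\sigma_i$. Thus Lemma~\ref{lem:step} applies with $\sigma=\sigma_i$. In \eqref{eq:schedule} we have $y,z\in(0,1)$, and $y+z\le1$ is equivalent to $\Phi^{-1}(y)+\Phi^{-1}(z)\le0$. Therefore $T_0,\dots,T_J$ is a schedule with $\rho=e^\lambda$, that is, with $1/\Gamma=1+e^{-\lambda}$. It remains to show that $J\ge k$.

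For $i<J$ we have $\delta_i\le0.15h_i\le\sigma_i$ and $h_{i+1}\le2h_i$. Using $u\le2\ln(1+u)$ for $u\in[0,1]$, we obtain
\begin{align*}
\frac1{h_i}-\frac1{h_{i+1}}\le\frac{h_{i+1}-h_i}{h_i^2}
=\frac14+h_i+\frac{\delta_i^2}{h_i^2}
&\le\frac14+4\cdot\frac{h_{i+1}-h_i}{h_i}+\frac{\delta_i}{\sigma_i}\\
&\le\frac14+8\ln\frac{h_{i+1}}{h_i}+2\ln\frac{\sigma_{i+1}}{\sigma_i}.
\end{align*}
We sum over $i<J$. Since $h_0,\sigma_0\ge\lambda$ and $h_J,\sigma_J\le1$, this gives $1/h_0-20\le J/4+10\ln(1/\lambda)$. Moreover $1/h_0=\frac{1}{2\lambda(1+8\lambda)}\ge\frac1{2\lambda}-4$. Hence
\[
J\ge\frac2\lambda-40\ln\frac1\lambda-96\ge k,
\]
where the last step uses $1/\lambda\le521k$.

Finally, $\sigma_0,\dots,\sigma_k$ can be computed to the required accuracy with $\poly(k,\log(1/\eta))$ bits of precision. Then $f_i$ can be evaluated by numerically inverting $L_i$, whose slope is at least $\frac12$.
\end{proof}

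\section{Algorithms on Dynamic Graphs}\label{sec:dynamic}

We now turn any schedule into a dynamic algorithm. Fix a $(k,\Gamma)$-schedule, and let $\eta\le\min\{\frac1{100},\frac1k\}$ be a power of two. For each $i$ we assume a table for a nondecreasing step function $\tilde f_i\ge0$ on $[0,1]$ with
\[
f_i-\eta/8\le\tilde f_i\le f_i .
\]
Since $f_i$ is $2$-Lipschitz, $O(1/\eta)$ entries suffice. For the schedule of Lemma~\ref{lem:schedule}, the tables are computed at initialization in time $\poly(k,1/\eta)$.

\begin{thm}\label{thm:reduction}
Given these tables, one can deterministically maintain an explicit matching of size at least $(\Gamma-O(k^2\eta))\cdot\mu(G)$ with worst-case update time $\Delta^{1/k}\cdot\poly(k,1/\eta,\log n)$.
\end{thm}

We run one copy of the algorithm for each power of two $s\in[1,2n]$, and output the largest of the copies' matchings. Every copy always holds a valid matching. We will show that copy $s$ holds a matching of size $\Gamma\mu(G)-O(k^2\eta s)$ whenever $\mu(G)\le s$. From now on we fix $s$.

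\subsection{Processing one batch}

Algorithm~\ref{alg:select} replaces the convex program of Proposition~\ref{prop:online}. It receives a set $C$ of candidate edges, earlier loads $X^{\mathrm{old}}\in[0,1]^V$, a batch index $i$, and a weight $w\le\eta^3$. It selects a set $K\subseteq C$ of edges, each of which gets weight $w$. Throughout the algorithm, $X_v$ stands for $X^{\mathrm{old}}_v+w\deg_K(v)$.

\begin{algorithm}[H]
\caption{$\textsc{Select}(C,X^{\mathrm{old}},i,w)$}\label{alg:select}
\begin{algorithmic}[1]
\State $K\gets\emptyset$
\Repeat
  \For{each $uv\in C\setminus K$ in turn}
    \State \textbf{if} $\tilde f_i(X_u)+\tilde f_i(X_v)<1-3\eta$ \textbf{then} add $uv$ to $K$
  \EndFor
  \State $\hat X\gets X$ \Comment{peak loads of this round}
  \For{each $uv\in K$ in turn}
    \State \textbf{if} $\tilde f_i(X_u)+\tilde f_i(X_v)>1-\eta$ \textbf{then} remove $uv$ from $K$
  \EndFor
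\Until{at most $\eta s/w$ edges were removed in this round}
\State \Return $K$, $X$ and $\hat X$
\end{algorithmic}
\end{algorithm}

The algorithm may stop while some discarded edges are no longer covered by the current scores. The next lemma shows that they are covered by the peak scores, which are only slightly larger in total. The bound on the number of rounds adapts the potential argument for the EDCS \cite{BS15}.

\begin{lem}\label{lem:select}
In Algorithm~\ref{alg:select} all loads stay at most $1$, and the output satisfies:
\begin{enumerate}
\item[(i)] $f_i(X_u)+f_i(X_v)\le1$ for all $uv\in K$;
\item[(ii)] $\tilde f_i(\hat X_u)+\tilde f_i(\hat X_v)\ge1-3\eta$ for all $uv\in C\setminus K$;
\item[(iii)] $\hat X\ge X$ and $\sum_v(\hat X_v-X_v)\le2\eta s$.
\end{enumerate}
If every subset of $C$ with maximum degree at most $1/w$ has at most $3s/w$ edges, then the algorithm stops within $1+6/\eta^2$ rounds.
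\end{lem}
\begin{proof}
Adding or removing $uv$ changes $f_i(X_u)+f_i(X_v)$ by at most $4w\le\eta/4$. So this sum is at most $1-\frac52\eta$ right after $uv$ is added, and at least $1-\frac32\eta$ right after $uv$ is removed. The first bound shows that loads stay at most $1$.

Consider the last round. Loads increase to $\hat X$ in the first scan and decrease from $\hat X$ in the second. An edge that survives the second scan has $f_i(X_u)+f_i(X_v)\le1-\eta+\eta/4$ when it is examined, and the sum can only decrease afterwards. This proves (i). An edge of $C\setminus K$ was either refused in the first scan or removed in the second. At that moment $\tilde f_i(X_u)+\tilde f_i(X_v)\ge1-3\eta$ and $X\le\hat X$, which proves (ii). The stopping rule gives (iii).

To bound the number of rounds, let
\[
\Psi=(1-2\eta)\,w|K|-\sum_v\int_{X_v^{\mathrm{old}}}^{X_v}f_i .
\]
By the two bounds in the first paragraph, every addition and every removal increases $\Psi$ by at least $\eta w/2$. So every round but the last increases $\Psi$ by at least $\eta^2s/2$. Initially $\Psi=0$, and under the hypothesis $\Psi\le w|K|\le3s$ at all times.
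\end{proof}

\subsection{Dynamic algorithm}

Let $r$ be the smallest power of two that is at least $\max\{2,\Delta^{1/k}\}$. We define weights and periods by
\[
w_i=\eta^3r^{\,i-k}\quad(0\le i\le k),\qquad w_{k+1}=1,\qquad P_i=\eta s/w_i .
\]
Then $w_0\le1/\Delta$, each $P_i$ is a (possibly fractional) power of two, and $P_i\ge2P_{i+1}$.

The algorithm has levels $1,\dots,k+1$. The first $k$ levels play the role of the batches, and the last computes an integral matching. As in the logarithmic method \cite{BS80} and in periodic recomputation \cite{GP13,BK22}, levels are rebuilt from scratch instead of being repaired.

\paragraph{Versions.}
A \emph{version} of level $i$ has a timestamp $t_i$. If $i\ge2$, it also has a \emph{parent}, which is a version of level $i-1$ with timestamp $t_{i-1}\le t_i$. Its content is given by Algorithm~\ref{alg:build}, in which objects with index $i-1$ belong to the parent. For $i=1$ we take $X^0=0$ and $F_0=\emptyset$. The multigraph $F_i$, with weight $w_i$ per edge, is a sparse substitute for all the weight placed by levels $1,\dots,i$.

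\begin{algorithm}[H]
\caption{Building a version of level $i$ with timestamp $t_i$}\label{alg:build}
\begin{algorithmic}[1]
\If{$i=1$}
  \State $C_1\gets G^{t_1}$
\Else
  \State $C_i\gets\{e\in G^{t_i} : e\in K_{i-1}\text{ or $e$ was inserted at a time in }(t_{i-1},t_i]\}$
\EndIf
\If{$i\le k$}
  \State $(K_i,X^i,\hat X^i)\gets\textsc{Select}(C_i,X^{i-1},i,w_i)$
  \State $F_i\gets$ the multiset union of $K_i$ and $\textsc{Thin}_r(F_{i-1}\cap G^{t_i})$
\Else
  \State $H\gets C_{k+1}\cup(F_k\cap G^{t_{k+1}})$
  \State $M\gets$ a matching in $H$ of size at least $(1-\eta)\mu(H)$ \Comment{Proposition~\ref{prop:static}}
\EndIf
\end{algorithmic}
\end{algorithm}

The loads $X^i$ are not adjusted when edges are deleted. A version stores $X^i_v$ and $\hat X^i_v$ only for endpoints of $C_i$, in a balanced search tree. For other nodes both values equal $X^{i-1}_v$. So any load can be found in $O(k\log n)$ time by following parent pointers. We keep a log of the updates, and store the graph in a persistent search tree, so that $G^{t_i}$ can still be read after time $t_i$.

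\paragraph{Scheduling.}
Initially every level has an empty version with timestamp $0$, and these versions form a chain of parents. After update $t$ we handle the levels in increasing order, giving each a budget of $B=r\cdot\poly(k,1/\eta,\log n)$ steps.
\begin{itemize}
\item If $P_i\ge1$, a build with timestamp $t$ starts whenever $P_i$ divides $t$. It runs for $B$ steps after each of the next $P_i$ updates, and is declared complete at time $t+P_i$.
\item If $P_i<1$, a build with timestamp $t$ starts after every update. It runs for $B$ steps and is declared complete at once.
\end{itemize}
The parent of a build is the latest complete version of level $i-1$ at the time the build starts. A version is \emph{void} if its build did not finish within the budget, or if its parent is void.

\paragraph{Output.}
A build of level $k+1$ ends by copying $M$ edge by edge into a new dictionary, skipping edges that are absent from the current graph. Every later deletion is applied to this dictionary immediately, also while it is being filled. The matching of copy $s$ is the dictionary of the latest complete version of level $k+1$, or the empty matching if that version is void.

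\medskip
By construction the output is a matching in the current graph, and the worst-case update time is as claimed in Theorem~\ref{thm:reduction}. It remains to show that the budget suffices when it matters, and that the matching is then large.

\subsection{The budget suffices}

Fix a time $t$ and let $G=G^t$. Consider the latest complete version of level $k+1$ and its ancestors. For the rest of Section~\ref{sec:dynamic}, the symbols $t_i,C_i,K_i,F_i,X^i,\hat X^i$ and $H$ refer to this chain of versions.

\begin{obs}\label{obs:stale}
For every $i\in[k+1]$ we have $t-t_i\le4P_i=4\eta s/w_i$.
\end{obs}
\begin{proof}
Once level $j$ has been handled at a given time, the timestamp of its latest complete version is at most $2P_j$ updates old. (If $P_j<1$, its age is zero.) Hence $t-t_i\le\sum_{j\ge i}2P_j\le4P_i$.
\end{proof}

\begin{lem}\label{lem:round}
Suppose the version of level $i\le k$ is not void. Then every edge has multiplicity at most $i$ in $F_i$, and
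\[
w_i\deg_{F_i}(v)\le X^i_v+8w_i\ \text{ for all }v,\qquad\qquad
w_i|F_i\cap G^{t_{i+1}}|\ge\sum_{j\le i}w_j|K_j|-4ik\eta s .
\]
\end{lem}
\begin{proof}
We use induction on $i$, with the case $i=0$ being trivial. Each level adds at most one copy of an edge, which gives the multiplicity bound. By Proposition~\ref{prop:thin} and $w_i=rw_{i-1}\ge2w_{i-1}$,
\[
w_i\deg_{F_i}(v)\le w_i\deg_{K_i}(v)+w_{i-1}\deg_{F_{i-1}}(v)+4w_i\le X^i_v+8w_{i-1}+4w_i\le X^i_v+8w_i .
\]
The same proposition gives $w_i|F_i|\ge w_i|K_i|+w_{i-1}|F_{i-1}\cap G^{t_i}|$. All edges of $F_i$ lie in $G^{t_i}$, and by Observation~\ref{obs:stale} at most $4P_i$ distinct ones are missing from $G^{t_{i+1}}$. Their copies have total weight at most $4P_i\cdot kw_i=4k\eta s$.
\end{proof}

\begin{lem}\label{lem:budget}
For a suitable budget $B=r\cdot\poly(k,1/\eta,\log n)$, if $\mu(G)\le s$ then no version in the chain is void.
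\end{lem}
\begin{proof}
Let $i\le k$, and let $K\subseteq G^{t_i}$ have maximum degree at most $1/w_i$. By \eqref{eq:trivial} applied to $K\cap G$, and by Observation~\ref{obs:stale},
\begin{equation}\label{eq:small}
w_i|K|\le2\mu(G)+4\eta s\le3s .
\end{equation}
So the call to \textsc{Select} at level $i$ takes $O(1/\eta^2)$ rounds, by Lemma~\ref{lem:select}.

Now let $i\in[k+1]$, and assume inductively that the earlier versions in the chain are not void. We bound the size of the input to the build. For $i=1$ we have $|C_1|\le2s\Delta+4P_1\le3s/w_0$. For $i\ge2$, the build reads $K_{i-1}$, at most $4P_{i-1}$ log entries, and $F_{i-1}$. The first two have total size at most $4s/w_{i-1}$, by \eqref{eq:small}. By Lemma~\ref{lem:round}, the multigraph $F_{i-1}$ with weight $w_{i-1}$ per edge has loads at most $2$ and multiplicities at most $k$. Arguing as for \eqref{eq:small}, we get $w_{i-1}|F_{i-1}|\le4s+4k\eta s\le8s$.

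The build therefore takes time $(s/w_{i-1})\cdot\poly(k,1/\eta,\log n)$. Since
\[
\frac{s}{w_{i-1}}=\frac{P_i}{\eta}\cdot\frac{w_i}{w_{i-1}}\le P_i\cdot\frac{r}{\eta^4},
\]
this is at most $P_i\cdot B$ for a suitable $B$. The build is allowed $\max\{P_i,1\}\cdot B$ steps, so it finishes.
\end{proof}

\subsection{Approximation ratio}

Assume that no version in the chain is void. Let $x^i$ give weight $w_i$ to each edge of $K_i$. The sequence $x^1,\dots,x^k$ has loads $X^1,\dots,X^k$, and it is balanced by Lemma~\ref{lem:select}(i). So Lemma~\ref{lem:account} applies with $y_v=\max_if_i(X^i_v)$.

We also need the peak scores. Let $\hat y_v$ be the maximum of $\tilde f_i(\hat X^i_v)$ over the levels $i\le k$ at which $v$ is an endpoint of $C_i$, and let $\hat y_v=0$ if there is no such level. Since $\tilde f_i\le f_i$ and $f_i$ is $2$-Lipschitz, Lemma~\ref{lem:select}(iii) gives
\begin{equation}\label{eq:peak}
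\sum_v\max\{\hat y_v-y_v,0\}\le4k\eta s .
\end{equation}

\begin{lem}\label{lem:covered}
Every edge $uv\in G^{t_{k+1}}\setminus C_{k+1}$ satisfies $\hat y_u+\hat y_v\ge1-3\eta$.
\end{lem}
\begin{proof}
We prove the bound for all $uv\in G^{t_i}\setminus C_i$ by induction on $i$. For $i=1$ there are no such edges. For $i\ge2$, such an edge is not in $K_{i-1}$ and was not inserted in $(t_{i-1},t_i]$, so it belongs to $G^{t_{i-1}}$. If it is in $C_{i-1}$, we apply Lemma~\ref{lem:select}(ii). Otherwise we apply the induction hypothesis.
\end{proof}

The edges of $C_{k+1}$ need not be covered, but they belong to $H$. As in the analysis of kernels in \cite{ACC18}, we can therefore place extra weight on any matching formed by them.

\begin{lem}\label{lem:primal}
For every matching $N\subseteq C_{k+1}$,
\[
\frac{\mu(H)}{1-2\eta}\ \ge\ \Gamma\cdot\Big(\sum_vy_v+\sum_{uv\in N}(1-y_u-y_v)\Big)-4k^2\eta s .
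\]
\end{lem}
\begin{proof}
We define a weighting $z$ of $H$ in two parts. First, put weight $w_k$ on each copy of each edge of $F_k\cap G^{t_{k+1}}$. By Lemmas~\ref{lem:round} and~\ref{lem:account}(a), this part has total weight at least $\Gamma\sum_vy_v-4k^2\eta s$. Second, add weight $1-\max\{X^k_u,X^k_v\}\ge0$ to each $uv\in N$. By Lemma~\ref{lem:account}(b), this amount is at least $\Gamma(1-y_u-y_v)$. So $\|z\|$ is at least the right-hand side of the lemma.

By Lemma~\ref{lem:round}, all loads of $z$ are at most $1+8\eta^3\le1+\eta$, and $z_e\le k\eta^3\le\eta^2$ for $e\notin N$. Applying Proposition~\ref{prop:light} to $z/(1+\eta)$ gives $\mu(H)\ge\frac{1-\eta}{1+\eta}\|z\|\ge(1-2\eta)\|z\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may assume that $G$ has an edge. Consider the copy with $\mu(G)\le s<2\mu(G)$. By Lemma~\ref{lem:budget}, its chain has no void version. Let $M^*$ be a maximum matching of $G^{t_{k+1}}$, and let $N=M^*\cap C_{k+1}$. By Lemma~\ref{lem:covered} and \eqref{eq:peak},
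\[
\sum_vy_v+\sum_{uv\in N}(1-y_u-y_v)\ \ge\ |N|+\sum_{uv\in M^*\setminus N}(y_u+y_v)\ \ge\ (1-3\eta)|M^*|-4k\eta s .
\]
By Observation~\ref{obs:stale}, at most $4\eta s$ updates occurred after time $t_{k+1}$. So $|M^*|\ge\mu(G)-4\eta s$, and Lemma~\ref{lem:primal} yields $\mu(H)\ge\Gamma\mu(G)-O(k^2\eta s)$. For the same reason, the output of this copy misses at most $4\eta s$ edges of $M$. Its size is thus at least $(1-\eta)\mu(H)-4\eta s\ge(\Gamma-O(k^2\eta))\mu(G)$.
\end{proof}

Our main results now follow.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:tradeoff}]
Apply Theorem~\ref{thm:reduction} to the schedule of Lemma~\ref{lem:schedule}, with $\eta=\Theta(\lambda^2/k^2)$ sufficiently small. Then $1/\eta=\poly(k)$, and the approximation ratio is at most
\[
1+e^{-\lambda}+O(k^2\eta)\ \le\ 2-\lambda+\lambda^2\ \le\ 2-\frac{2}{2/\lambda+4}\ =\ 2-\frac{2}{k+40\ln k+1004}.
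\]
This proves Theorem~\ref{thm:tradeoff}. For Theorem~\ref{thm:main}, take $\Delta=n$ and $k=\lceil\log n/\log\log n\rceil$. Then $n^{1/k}\le\log n$, and the ratio is $2-(2-o(1))\frac{\log\log n}{\log n}$.
\end{proof}

\subsection{Vertex cover in bipartite graphs}

\begin{thm}\label{thm:cover}
In a fully dynamic bipartite graph with a fixed bipartition $V=U\cup W$, a vertex cover can be maintained deterministically with the approximation ratio and update time of Theorem~\ref{thm:tradeoff}. The cover is stored as a union of $k+2$ lists, and membership can be tested in time $O(k\log n)$.
\end{thm}
\begin{proof}
For each $\theta\in\{\eta,2\eta,\dots,1-4\eta\}$ and each vector $q\ge0$, let
\[
S_\theta(q)=\{u\in U: q_u\ge\theta\}\cup\{v\in W: q_v\ge1-3\eta-\theta\}.
\]
This set covers every edge with $q_u+q_v\ge1-3\eta$. A node $v$ belongs to it for at most $q_v/\eta$ values of $\theta$. So its average size over $\theta$ is at most $\sum_vq_v/(1-4\eta)$.

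For each $\theta$, a version of level $i\le k$ additionally stores the nodes that first enter $S_\theta(\hat y)$ at that level. A version of level $k+1$ computes, for each $\theta$, a $(1+\eta)$-approximate cover of the edges of $C_{k+1}$ that $S_\theta(\hat y)$ misses. It then chooses the $\theta$ for which the two parts together are smallest. This increases the build times by a $\poly(1/\eta)$ factor. The last list consists of the endpoints in $U$ of the edges inserted after time $t_{k+1}$, and is read from the log. Membership in it is tested by storing the time of the latest insertion at each node.

By Lemma~\ref{lem:covered}, every copy whose chain is not void holds a vertex cover of $G$. We output the one whose lists have the smallest total length, or the empty set if $G$ has no edges.

Consider the copy with $\mu(G)\le s<2\mu(G)$. By duality for bipartite maximum weight matching, there are a matching $N\subseteq C_{k+1}$ and a vector $q\ge0$ such that
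\[
q_u+q_v\ge1-y_u-y_v\ \text{ for all } uv\in C_{k+1},\qquad\qquad \sum_vq_v=\sum_{uv\in N}(1-y_u-y_v).
\]
Let $y^*_v=\max\{y_v,\hat y_v\}+q_v$. By Lemma~\ref{lem:primal}, \eqref{eq:peak} and $\mu(H)\le\mu(G)+4\eta s$, we have $\sum_vy^*_v\le\mu(G)/\Gamma+O(k^2\eta s)$. Each set $S_\theta(y^*)$ contains $S_\theta(\hat y)$ and covers $C_{k+1}$. So the total length of the lists is at most $\frac{1+\eta}{1-4\eta}\sum_vy^*_v+4\eta s\le(1/\Gamma+O(k^2\eta))\mu(G)$. Every vertex cover has size at least $\mu(G)$, and we conclude as for Theorem~\ref{thm:tradeoff}.
\end{proof}

\section{Conclusion and Future Directions}

We showed that explicit matchings with ratio below $2$ can be maintained in polylogarithmic time, and that ratio $2-\eps$ costs only $n^{O(\eps)}$ time per update. Three questions stand out.

\paragraph{A constant margin.}
Can an explicit $1.99$-approximate matching be maintained in polylogarithmic time, or even in $n^{o(1)}$ time? By Remark~\ref{rem:tight}, a better schedule cannot achieve this. The streaming lower bound of \cite{AJX26} suggests that such an algorithm would have to search among the edges that it previously discarded.

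\paragraph{Revising earlier levels.}
Our analysis treats the weights of each level as final, although later levels could redistribute weight on the selected edges at little cost. Remark~\ref{rem:tight} does not apply to such algorithms. Can they gain $\omega(1/k)$ over the ratio $2$?

\paragraph{Few levels.}
What is the largest $\Gamma$ for which a $(k,\Gamma)$-schedule exists when $k$ is small? By Theorem~\ref{thm:reduction}, any such schedule yields a deterministic algorithm with worst-case update time.

\appendix
\section*{APPENDIX}

\section{Proofs of basic building blocks}\label{app:blocks}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Join a new node to all nodes of odd degree. In each component, color the edges of an Euler circuit alternately red and blue. Each passage through a node uses one edge of each color, except possibly for the pair formed by the first and last edges of the circuit. So each color has at most $\deg_F(v)/2+2$ edges at any original node $v$. Discard the new node and keep the color with more remaining edges. Repeating this $\log_2r$ times leaves at least $|F|/r$ edges, and degrees at most $\deg_F(v)/r+2(1+\frac12+\frac14+\cdots)$.
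\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
By Edmonds' theorem \cite{Edm65}, a fractional matching is a convex combination of matchings if it puts weight at most $(|S|-1)/2$ inside every odd set $S$. We check this condition for $(1-\eta)z$. If $|S|\ge1/\eta$, the weight inside $S$ is at most $(1-\eta)|S|/2\le(|S|-1)/2$. Otherwise, the edges of $N$ inside $S$ have $z$-weight at most $(|S|-1)/2$, and the other edges inside $S$ have $z$-weight at most $\eta^2\binom{|S|}{2}\le\eta(|S|-1)/2$. The condition follows from $(1-\eta)(1+\eta)\le1$.
\end{proof}

\section{Proof of Lemma~\ref{lem:step}}\label{app:step}

Let $g_a(t)=e^{at-t^2/2}$, and let $\varphi=\Phi'$. We have
\[
\varphi(a-t)=\varphi(a)\,g_a(t)\qquad\text{and}\qquad\varphi(a+\sigma-t)=\varphi(a)\,e^{-\sigma a-\sigma^2/2}\,g_a(t)\,e^{\sigma t}.
\]
Hence, with $\ell=a-a'\in(0,\infty]$,
\[
\frac{\Phi(a+\sigma+\delta)-\Phi(a'+\sigma)}{\Phi(a)-\Phi(a')}=e^{-\sigma a-\sigma^2/2}\,R(a,\ell),
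\qquad\text{where}\quad
R(a,\ell)=\frac{\int_{-\delta}^{\ell}g_a(t)e^{\sigma t}\,dt}{\int_0^{\ell}g_a(t)\,dt}\ge1 .
\]
The same identity holds for $b$, with $\ell'=b-b'$. Since $a+b\le0$ and $h=2\lambda+\sigma^2$, it suffices to prove that
\begin{equation}\label{eq:goal}
R(a,\ell)\cdot R(b,\ell')\ge e^{h}.
\end{equation}
Let $D=h/\sigma$. For $d\ge0$ define
\[
\psi(a,d)=\int_0^de^{at}(d-t)\,dt .
\]
The function $\psi$ is nondecreasing in both arguments. For fixed $a$, it increases continuously from $0$ to $\infty$ with $d$. Our first claim removes the dependence on $\ell$.

\begin{claim}\label{clm:R}
If $a\le8/D$, $0\le d\le D$ and $\psi(a,d)\le D^2/8$, then $R(a,\ell)\ge e^{\sigma d}$ for every $\ell\in(0,\infty]$.
\end{claim}
\begin{proof}
We must show that
\[
\int_{-\delta}^0g_a(t)e^{\sigma t}\,dt\ \ge\ \int_0^\ell g_a(t)\big(e^{\sigma d}-e^{\sigma t}\big)\,dt .
\]
The integrand on the right is negative for $t>d$. For $t\in[0,d]$ it is at most $e^{at}\cdot\sigma e^{h}(d-t)$. So the right side is at most
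\[
\sigma e^h\psi(a,d)\le\frac{e^hh^2}{8\sigma}=\frac{e^h\delta}{1+4h}.
\]
The left side is at least $\delta\exp(-8\delta/D-\delta^2/2-\sigma\delta)$. From $h\le\min\{\sigma,\frac1{20}\}$ we get $8\delta/D=(1+4h)h\le1.2h$, as well as $\delta\le0.15h$ and $\sigma\delta\le0.15h^2$. So the left side is at least $\delta e^{-1.3h}$. The claim follows because $e^{2.3h}\le1+4h$ for $0\le h\le\frac1{20}$.
\end{proof}

The second claim shows that what is lost at $a$ is recovered at $-a$.

\begin{claim}\label{clm:roots}
Let $m\ge0$, and let $d_+,d_->0$ satisfy $\psi(m,d_+)=\psi(-m,d_-)=D^2/8$. Then $d_++d_-\ge D$.
\end{claim}
\begin{proof}
If $m=0$ then $d_+=d_-=D/2$. Otherwise $m^2\psi(\pm m,d)=e^{\pm md}-1\mp md$. So $md_+$ and $-md_-$ are the two roots of the equation
\[
e^u-1-u=m^2D^2/8 .
\]
Write them as $c+\beta$ and $c-\beta$, where $\beta=m(d_++d_-)/2$. Subtracting the two equations gives $e^c=\beta/\sinh\beta$. Averaging them then gives
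\[
\frac{m^2D^2}{8}=e^c\cosh\beta-1-c=(\beta\coth\beta-1)+\ln\frac{\sinh\beta}{\beta}\le\frac{\beta^2}{3}+\frac{\beta^2}{6}=\frac{\beta^2}{2}.
\]
Here we used $\beta\cosh\beta\le(1+\beta^2/3)\sinh\beta$ and $\sinh\beta\le\beta e^{\beta^2/6}$, both of which hold coefficient by coefficient in the power series. Hence $\beta\ge mD/2$, as claimed.
\end{proof}

We now prove \eqref{eq:goal}. By symmetry assume that $a\ge b$, and let $m=\max\{a,0\}$. Then $a\le m$ and $b\le-m$.

If $m>8/D$, then $\psi(b,D)\le D\int_0^\infty e^{-mt}\,dt=D/m\le D^2/8$. Claim~\ref{clm:R} gives $R(b,\ell')\ge e^{\sigma D}=e^h$. Since $R(a,\ell)\ge1$, this proves \eqref{eq:goal}.

If $m\le8/D$, take $d_+$ and $d_-$ as in Claim~\ref{clm:roots}. By the monotonicity of $\psi$, Claim~\ref{clm:R} applies to $a$ with $d=\min\{d_+,D\}$, and to $b$ with $d=\min\{d_-,D\}$. These two values sum to at least $D$. So $R(a,\ell)R(b,\ell')\ge e^{\sigma D}=e^h$, which completes the proof. \qed

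\end{document}
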